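\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{con}[thm]{Conjecture}
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{D}[thm]{Definition}
\numberwithin{equation}{section}

\title[A uniform bound for torsion anomalous varieties]{A uniform polynomial bound for torsion anomalous varieties of small relative codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $V$ be a subvariety of an abelian variety $A$ over $\Qb$. We prove that the maximal $V$-torsion anomalous varieties of relative codimension at most $\max(1,\frac14\codim V)$ have total degree bounded by a polynomial in $\deg V$. The bound depends neither on the height of $V$ nor on its field of definition, and $A$ need not have CM. For $V$ of codimension two it covers all maximal torsion anomalous varieties.
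\end{abstract}
\maketitle

\section{Introduction}
Throughout, $A$ is an abelian variety of dimension $n$ over $\Qb\subset\C$, and $V\subsetneq A$ is an irreducible subvariety over $\Qb$. Degrees refer to a fixed symmetric very ample line bundle $L$.

\begin{D}
A \emph{torsion variety} is a translate of an abelian subvariety by a torsion point. For an irreducible $Y\subseteq A$, let $\langle Y\rangle$ be the smallest torsion variety containing $Y$. The \emph{relative codimension} of $Y$ is $\delta(Y)=\dim\langle Y\rangle-\dim Y$.
\end{D}

\begin{D}
We call $Y$ \emph{$V$-torsion anomalous} if it is a component of $V\cap\langle Y\rangle$ and $\delta(Y)<\codim V$. It is \emph{maximal} if it is maximal for inclusion among such varieties.
\end{D}

These notions go back to Bombieri, Masser and Zannier \cite{BMZ}. The Torsion Anomalous Conjecture (TAC) asserts that the maximal $V$-torsion anomalous varieties are finite in number.

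Checcoli and Viada \cite{CV}, extending \cite{CVV}, proved this in relative codimension one when $A$ has CM and $\codim V$ exceeds the dimension of every simple factor of $A$. Their bounds are effective. They grow like powers of $\deg V$, of the height $h(V)$ and of the degree of the field of definition of $V$. Hubschmid and Viada \cite{HV} treated codimension two in powers of any elliptic curve, and Habegger and Pila \cite{HP} treated curves. A recent preprint of OpenAI \cite{OAI} proves the TAC in general, without a uniform bound. Dill and Ottolini \cite{DO} also report announcements of an effective Zilber--Pink theorem. We use none of these finiteness results.

In relative codimension zero much more is known. By R\'emond's theorem \cite{Re00}, the number of maximal torsion varieties in $V$ is bounded by a polynomial in $\deg V$ alone. This suggests the following.

\begin{con}\label{poly}
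There is $\kappa=\kappa(A,L)$ such that, for every $V$, the degrees of the maximal $V$-torsion anomalous varieties add up to at most $(2\deg V)^\kappa$.
\end{con}

The usual passage from finiteness to uniformity applies the Zilber--Pink conjecture to fibred powers of a family, as in \cite{St}. The number of factors grows with $\deg V$, so it gives no polynomial bound. We know of no earlier bound of this shape for arbitrary $V$ in any positive relative codimension. We prove:

\begin{thm}\label{main}
Let $A$ be any abelian variety over $\Qb$. There is $\kappa=\kappa(A,L)$ such that, for every irreducible $V\subsetneq A$,
\[
\sum_Y\deg Y\le(2\deg V)^{\kappa},
\]
where $Y$ runs over the maximal $V$-torsion anomalous varieties with
\[
\delta(Y)\le\max\left(1,\tfrac14\codim V\right).
\]
\end{thm}

Two consequences are immediate. For the second, note that Galois conjugation over a field of definition of $A$ and $V$ permutes the varieties $Y$.

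\begin{cor}
Conjecture \ref{poly} holds for subvarieties of codimension two.
\end{cor}

\begin{cor}
Let $A$ and $V$ be defined over $k\subseteq\Qb$. Each $Y$ in Theorem \ref{main} satisfies $\deg Y\le(2\deg V)^\kappa$ and $[k(Y):k]\le(2\deg V)^\kappa$.
\end{cor}

No linear bound is possible when $n\ge2$. Indeed, if $C$ is a smooth complete intersection curve through $0$, then $[m]^{-1}C$ is irreducible of degree $m^{2n-2}\deg C$ and contains $m^{2n}$ torsion points.

We do not prove Conjecture \ref{poly} in larger relative codimension. There the proof loses the transversality statement \eqref{star}, which confines the heights of the relevant points to boundedly many scales. We also do not compute $\kappa$, and we give no bound for the height of $Y$.

Section \ref{red} reduces the theorem to a statement about points. Section \ref{prod} proves a height inequality on a product whose factors carry points of very different heights. Section \ref{bog} proves a Bogomolov type statement modulo a possibly irrational subspace, at the scale of the height of the variety. This is the step that removes the dependence on $h(V)$. The two are combined in Section \ref{pts}.

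Several ideas come from elsewhere. Approximating subgroups by finitely many and then applying a Bogomolov bound is the strategy of Viada \cite{Vi}. Proposition \ref{ineq} is a weighted relative of Habegger's height inequality \cite{Ha}. From \cite{OAI} we take the separation of heights into scales, the replacement of a variety by the product of its projections, and the use of the product theorem there. Lemma \ref{dir} is a polynomial version of a finiteness result of R\'emond \cite{Re09}. The first half of Section \ref{bog} is a quantitative form of the argument of Ullmo \cite{Ul} and Zhang \cite{Zh98}. The multiplicity bound in its second half was suggested by \cite{CP} and \cite{Wa}.

\section{Preliminaries}

\subsection{Heights and subgroups}
Replacing $L$ by a power, we assume that $A\subset\PP^l$ is projectively normal and cut out by quadrics, and that addition is locally given by forms of bidegree $(2,2)$. On $A^s$ we use the product polarisation, again written $L$. The degree of a closed set is the sum of the degrees of its components. Constants in $\ll$ and $O(\cdot)$ depend only on $(A,L)$.

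We write $h$ for the Weil height of a projective point or of the coefficient vector of a form. The space $\cH=A(\Qb)\otimes\R$ carries the norm $|x|=\hat h(x)^{1/2}$, and $\mu(W)$ is the essential minimum of $\hat h$ on $W$. For a point $x$, let $B_x$ be the abelian subvariety of which $\langle x\rangle$ is a translate. Its dimension is the \emph{rank} of $x$.

Matrices over $\End(A)_\R$ act on the powers of $\cH$ and of $\Lie A$, and the Rosati transpose is the adjoint in both cases. A subspace $K\subseteq\Lie A^s$ is \emph{admissible} if it is the image of such a matrix. The orthogonal projector $p_K$ onto $K$ is then such a matrix too, and we put $\psi_K=1-p_K$.

For $W$ irreducible of dimension $w$, the symbol $T_W\subseteq\Lie A$ stands for the tangent space at a general point. The class $\psi^*L$ has Hermitian form $|\psi\xi|^2$, so
\begin{equation}\label{rank}
(\psi^*L)^j\cdot L^{w-j}\cdot W>0\iff\psi\text{ has rank at least $j$ on }T_W.
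\end{equation}
This intersection number is a polynomial in the coordinates of $\psi$. Its coefficients are rational, have bounded denominators, and are $O(\deg W)$.

\subsection{Moderate numbers and thick sets}
Suppose Theorem \ref{main} is false. For each $\nu\in\mathbb N$ choose $V_\nu$ violating it with $\kappa=\nu$, and fix a non-principal ultrafilter on $\mathbb N$. From now on numbers, varieties, sets and maps are sequences indexed by $\nu$. An assertion holds if it holds on a set of indices in the ultrafilter. The word \emph{fixed} means independent of $\nu$. We write ${}^*\Q\subset{}^*\R$ for the ultrapowers.

Put $t=2\deg V$. A number $a$ is \emph{moderate} if $|a|\le t^k$ for some fixed $k$. It is \emph{negligible} if $|a|\le t^{-k}$ for all fixed $k$. The same words apply to vectors and homomorphisms through their norms. We write $a\preceq b$ if $a/b$ is moderate. Such a bound, if true for every member of a finite set, is uniform on that set: take the worst member for each $\nu$.

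Let $W$ be irreducible, of positive dimension and moderate degree. For a finite $\Sigma\subset W$, let $T(\Sigma)$ be the least degree of a proper closed subset of $W$ containing $\Sigma$. We call $\Sigma$ \emph{thick} in $W$ if $T(\Sigma)$ is not moderate. Thickness survives the removal of a proper closed subset of moderate degree. By B\'ezout's theorem it also survives taking the image under a moderate endomorphism that does not contract $W$ to a point.

\begin{lem}\label{box}
A map from a thick set to a ball of moderate radius in a Euclidean space of fixed dimension $k$ is constant up to a negligible error on some thick subset.
\end{lem}
\begin{proof}
Cut the ball into $O_k(T(\Sigma)^{1/2})$ cells of diameter $T(\Sigma)^{-1/2k}$ times its radius, and use the subadditivity of $T$.
\end{proof}

Let $\Q_0\subseteq{}^*\Q$ be the field of fractions of the moderate integers. By the rational root test it is algebraically closed in ${}^*\Q$. A real closed field between $\Q_0$ and ${}^*\R$ is \emph{tame} if its elements are moderate and it is linearly disjoint from ${}^*\Q$ over $\Q_0$. A negligible element of a tame field is zero.

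\begin{lem}\label{tame}
Any fixed number of moderate numbers can be moved into one tame field by negligible changes.
\end{lem}
\begin{proof}
The moderate numbers form a convex valuation ring whose maximal ideal consists of the negligible ones. Its residue field is ordered and contains $\Q_0$. Choose a transcendence basis over $\Q_0$ among the residues of the given numbers. Lift it to a tuple $u$ whose entries are algebraically independent over $\Q$ for each $\nu$.

The field $\Q_0(u)$ consists of moderate numbers, hence so does its algebraic closure $\mathfrak K$ in ${}^*\R$. The image of $\mathfrak K$ in the residue field is real closed, so it contains the given residues. Finally $\mathfrak K$ is free from the regular extension ${}^*\Q$ of $\Q_0$, and therefore linearly disjoint from it.
\end{proof}

An admissible $K$ is \emph{tame} if the coordinates of $p_K$ lie in a tame field. If $K$ is tame and $\deg W$ is moderate, then the number in \eqref{rank}, for $\psi=\psi_K$, is either zero or has moderate inverse.

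Let admissible subspaces $U_x$ be given for $x$ in a thick set. By the two lemmas, after passing to a thick subset there is a tame $K$ such that $p_K-p_{U_x}$ is negligible for all $x$. We call $K$ a \emph{limit} of the $U_x$. It has the same dimension as they do. Several limits can be taken in the same tame field, and inclusions are then preserved.

\subsection{Main ingredients}
The statements in this subsection concern ordinary objects. They will be applied for each $\nu$.

\subsubsection{Siegel's lemma and the essential minimum}
We use the absolute Siegel lemma that follows from Zhang's theorem on successive minima (\cite{Zh95}; see \cite[\S4]{DP}). It says that a subspace of $\Qb^N$ of codimension $j$, defined by linear forms of height at most $B$, has a basis whose heights add up to at most $jB+N\log N$.

If $W\subseteq A$ is a component of the zero set of forms of degree at most $d$ and height at most $B$, then the arithmetic B\'ezout theorem \cite{Ph} and Zhang's inequality give
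\begin{equation}\label{bez}
\mu(W)\le(2d)^{O(1)}(B+1).
\end{equation}

\begin{lem}\label{ess}
Let $W\subseteq A$ be irreducible of dimension $w\ge1$ and degree $d$. Suppose that its points of height at most $B$ lie in no proper closed subset of degree at most $2d^2$. Put $B'=B+\log2d$. After an integral change of coordinates with entries at most $(2d)^{O(1)}$, the map $(X_0:\dots:X_w)$ is finite on $W$, and the minimal polynomials $f_j(X_0,\dots,X_w,X_j)$, $j>w$, satisfy $h(f_j)\ll B'\deg f_j$. Moreover $\mu(W)\ll B'$.
\end{lem}
\begin{proof}
Choose $X_0,\dots,X_w$ so that the Chow form of $W$ does not vanish on them. Then $f_j$ is monic in $X_j$, of degree $e\le d$. A form of degree $2e$ in $X_0,\dots,X_w,X_j$ vanishes at the given points exactly when $f_j$ divides it. These multiples account for at least $2^{-w-1}$ of the dimension. Siegel's lemma gives one of height $\ll eB'$, and Gelfond's inequality gives the same bound for $f_j$.

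Over a general point of $\PP^w$ whose coordinates are roots of unity, the fibre has $d$ points, and each root of $f_j$ occurs $d/e$ times. The average height on this fibre is therefore $\ll B'$. Taking a lowest point in each such fibre gives a dense subset of $W$.
\end{proof}

\subsubsection{Ax's theorem}
Let $U\subseteq\Lie A$ be a complex subspace and $\Lambda$ an irreducible analytic germ in a translate of $\exp U$. Let $F$ be the Zariski closure of $\Lambda$, and $H$ the abelian subvariety generated by $F-F$. Ax's theorem (\cite{Ax}; see \cite[Theorem 5.3]{HP}) states that $\dim H-\dim F\le\dim U-\dim\Lambda$.

\begin{lem}\label{ax}
For every irreducible $Z\subseteq A$ and complex subspace $U\subseteq\Lie A$, there is an abelian subvariety $H$ with $U\cap T_Z\subseteq\Lie H\subseteq U+T_Z$.
\end{lem}
\begin{proof}
On a dense open subset of $Z$, the spaces $U\cap T_zZ$ have constant dimension and are tangent to the local fibres $\Lambda$ of the logarithm modulo $U$. Define $F$ and $H$ for such a fibre, and apply Ax's theorem with $U\cap\Lie H$. At each $z\in\Lambda$ that is smooth on $F$, counting dimensions gives $\Lie H=(U\cap\Lie H)+T_zF$. So both inclusions hold at $z$.

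For given $H$ the inclusions define a constructible subset of $Z$, and there are countably many $H$. If none of these subsets were dense, a fibre through a very general point would contain such a $z$ outside all of them. This is impossible.
\end{proof}

\subsubsection{The product theorem}
Let $F\ne0$ be a form of multidegree $(d_1,\dots,d_s)$ on $\prod\PP^{w_i}$. Its \emph{index} at a point is the least value of $\sum|a_i|/d_i$ over the derivatives $\partial^{a_1}\cdots\partial^{a_s}F$ that do not vanish there.

\begin{lem}\label{fal}
There is $C$, depending only on the $w_i$, with the following property. If $0<\sigma<1$ and $d_{i+1}/d_i\ge(2/\sigma)^C$ for all $i<s$, then the points of index at least $\sigma$ lie in $\bigcup\mathrm{pr}_i^{-1}(Z_i)$, where $Z_i\subsetneq\PP^{w_i}$ is closed of degree at most $(2/\sigma)^C$.
\end{lem}
\begin{proof}
Put $D=\sum w_i$ and $\eps=\sigma/(D+1)$. Each such point lies on a common component $Z$ of the loci of index $\ge j\eps$ and $\ge(j+1)\eps$, for some $1\le j\le D$. By Faltings' product theorem \cite{Fa}, in the explicit form \cite[Theorem 1]{Ev}, $Z$ is a product of subvarieties. Let $e_i$ be their codimensions.

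The derivatives defining the first locus vanish on $Z$ together with their own derivatives of weight at most $\eps$. So they define a scheme of length at least $\prod(\eps d_i/D)^{e_i}$ along $Z$. By B\'ezout's inequality, the products of the degrees of the factors, summed over all $Z$ with given $j$ and $(e_i)$, total at most $D!\,(D/\eps)^D$. Now select a proper factor of each $Z$.
\end{proof}

\subsubsection{An interpolation estimate}
For $N$ very ample and $Y$ irreducible of dimension $w$, one has the classical bound
\begin{equation}\label{hilb}
h^0(Y,N)\le N^w\cdot Y+w.
\end{equation}

\begin{lem}\label{interp}
Let $P$ be $A$ or $\PP^l$, put $p=\dim P$, and let $N$ be very ample on $P$. Let $\mathfrak a\subseteq\mathfrak b$ be ideal sheaves, with $\mathfrak a$ generated by sections of $N$. Let $Z$ be a component of the zero set of $\mathfrak a$, and let $e$ be the length of $\mathcal O_P/\mathfrak b$ along $Z$. Then $\mathfrak b$ imposes at least $e\,(N^{\dim Z}\cdot Z)$ conditions on $H^0(P,(p+1)N)$.
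\end{lem}
\begin{proof}
Add $\dim Z$ general sections of $N$ to both ideals, obtaining $\mathfrak a'\subseteq\mathfrak b'$. These sections cut $Z$ in $N^{\dim Z}\cdot Z$ points. Each is an isolated zero of $\mathfrak a'$, and $\mathcal O_P/\mathfrak b'$ has length $e$ there. The multiplier ideal $\mathcal J=\mathcal J(\mathfrak a'^p)$ is trivial off the zeros of $\mathfrak a'$, and lies in $\mathfrak a'$ by Skoda's theorem. Nadel's theorem gives $H^1(P,\mathcal J\otimes(p+1)N)=0$; see \cite[\S\S9.4, 9.6]{La}. Hence $H^0(P,(p+1)N)$ surjects onto the sum of the stalks of $\mathcal O_P/\mathfrak b'$ at these points.
\end{proof}

\subsubsection{Yuan's inequality}
Let $X$ be normal and projective of dimension $D$ over a number field. Let $\bar P,\bar Q$ be nef adelic $\Q$-line bundles with $P-Q$ nef and big. Yuan's bigness theorem \cite{Yu}, with Minkowski's theorem, gives
\begin{equation}\label{yuan}
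\liminf_k h_{\bar P-\bar Q}(x_k)\ge\frac{\bar P^{D+1}-(D+1)\bar P^D\cdot\bar Q}{(D+1)(P-Q)^D}
\end{equation}
for every generic sequence $(x_k)$ in $X$. The case $\bar Q=0$ is Zhang's inequality.

\subsubsection{A quantitative Mordell--Lang theorem}
\begin{thm}[R\'emond \cite{Re00}]\label{ml}
Let $W\subseteq A$ be a subvariety and $\Gamma\subset A(\Qb)$ a subgroup of finite rank $\rho$. Then $W\cap\Gamma$ is covered by at most $(2\deg W)^{O(\rho+1)}$ translates of abelian subvarieties contained in $W$.
\end{thm}

\section{From torsion anomalous varieties to points}\label{red}

For irreducible $W$ and a subspace $K\subseteq\Lie A$, put
\[
K^+=\{\xi\in\Lie A:\ \xi\in K+T_xW\text{ for general }x\in W\}.
\]
Let $H(W,K)$ be the largest abelian subvariety with Lie algebra in $K^+$. Note that $0^+$ is the Lie algebra of the stabiliser of $W$. An abelian subvariety is \emph{moderate} if its projector has coordinates in $\Q_0$. It is then the identity component of the kernel of a moderate endomorphism.

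\begin{lem}\label{hull}
If $\deg W$ is moderate and $K$ is tame, then $H(W,K)$ is moderate. It does not change if $K$ is replaced by a tame subspace at negligible distance.
\end{lem}
\begin{proof}
Let $j$ be the rank of $\psi_K$ on $T_W$. An element $u\in\End(A)_\R$ has image in $K^+$ exactly when $(\xi,\xi')\mapsto\psi_K(\xi+u\xi')$ has rank at most $j$ on $T_{W\times A}$. By \eqref{rank} this is a polynomial condition on $(u,p_K)$ over $\Q_0$.

The linear space of such $u$ is thus definable, hence defined, over a tame field. By linear disjointness its ${}^*\Q$-rational part has a basis $(u_i)$ over $\Q_0$. Then $H(W,K)$ is the image of $\sum u_iu_i^\dagger$, so it is moderate. For the last assertion, two tame tuples at negligible distance satisfy the same equations over $\Q_0$.
\end{proof}

Put $r^*=r+1$ for $r\le1$ and $r^*=4r$ for $r\ge2$. An irreducible $F\subseteq V$ with $\delta(F)<\codim V$ lies in a torsion anomalous variety. So each $Y$ in Theorem \ref{main} satisfies
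\begin{equation}\label{opt}
\delta(F)\ge\delta(Y)^*\quad\text{for all irreducible $F$ with }Y\subsetneq F\subseteq V.
\end{equation}

\begin{lem}\label{dir}
If $Y$ satisfies \eqref{opt}, then the abelian subvariety $H$ generated by $Y-Y$ is moderate, and so is $\deg Y$.
\end{lem}
\begin{proof}
We may assume $a=\dim Y>0$. By \eqref{opt}, $Y$ is a component of the intersection of $V$ with a translate of $H$. By B\'ezout's theorem it is enough to treat $H$.

Choose an irreducible $Z$ of moderate degree and least dimension with $Y\subseteq Z\subseteq V$. The points where $Z$ is singular or $\dim(\Lie H\cap T_zZ)$ jumps are cut out by Jacobian minors, whose degree is moderate whatever $H$ is. So $Y$ is not contained in this locus, and $\dim(\Lie H\cap T_Z)=a$.

Consider the admissible $U$ with $\dim U=\dim H$ and $\dim(U\cap T_Z)\ge a$. By \eqref{rank} their projectors form a real algebraic set over $\Q_0$. We claim that $\Lie H$ is an isolated point of it. Its projector is then algebraic over $\Q_0$ and rational over ${}^*\Q$, which proves the lemma.

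If the claim fails, we have for each $\nu$ a non-constant analytic arc $U_\tau$ in this set with $U_0=\Lie H$. Finitely many tangent spaces $T_zY=U_0\cap T_zZ$ at general points of $Y$ span $U_0$. So, for small $\tau$, the spaces $U_\tau\cap T_zZ$ at general points of $Z$ have dimension $a$ and span $U_\tau$. Lemma \ref{ax} then gives $H_\tau$ with $U_\tau\subseteq\Lie H_\tau\subseteq U_\tau+T_Z$.

Uncountably many $H_\tau$ equal one $H'$. By analyticity $\Lie H'$ contains every $U_\tau$, so $H\subsetneq H'$. Also $\dim(\Lie H'+T_Z)=\dim(\Lie H+T_Z)$. Hence a component $F\supseteq Y$ of a fibre of $Z\to A/H'$ has dimension at least $a+\dim H'-\dim H$. Since $F\subseteq\langle Y\rangle+H'$, we get $\delta(F)\le\delta(Y)$, against \eqref{opt}.
\end{proof}

The rest of the paper proves the following statement.

\begin{propo}\label{points}
Let $W\subseteq A$ be irreducible, of positive dimension and moderate degree. Let $\Sigma\subset W$ be a finite set of points of rank $r$. Suppose that $\delta(F)\ge r^*$ for each irreducible $F\subseteq W$ of positive dimension that meets $\Sigma$. Then $\Sigma$ is not thick.
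\end{propo}

\begin{proof}[{\bf Proof of Theorem \ref{main}, assuming Proposition \ref{points}}]
By the choice of $V$, there is a finite family of varieties $Y$ satisfying \eqref{opt} whose total degree is not moderate. By Lemma \ref{dir}, their number is not moderate, while the number of associated $H$ is. So we may assume that they share $H$, the dimension $a$ and the relative codimension $\rho$. Let $\pi$ be a moderate endomorphism whose kernel has identity component $H$, and put $e=\dim H-a$. Each $\pi(Y)$ is a point of rank $r=\rho-e$, and moderately many $Y$ lie over it.

Take an irreducible $Z\subseteq V$ of moderate degree and least dimension that contains a non-moderate number of the $Y$. Then $W=\pi(Z)$ has positive dimension. The map $Z\to W$ is smooth outside a proper closed set of moderate degree. We keep only those $Y\subseteq Z$ that are not contained in this set. By the minimality of $Z$, their images form a thick set $\Sigma\subset W$.

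Let $F'\subseteq W$ be irreducible of positive dimension and contain $\pi(Y)$. By smoothness, $Y$ lies in a component $F$ of $Z\cap\pi^{-1}(F')$ of dimension $a+\dim F'$. Thus $\rho^*\le\delta(F)\le e+\delta(F')$, and $\delta(F')\ge\rho^*-e\ge r^*$. This contradicts Proposition \ref{points}.
\end{proof}

\section{A height inequality on products}\label{prod}

Let $W_1,\dots,W_s\subseteq A$, with $s\le n+1$, be irreducible of positive dimensions $w_i$ and moderate degrees. Put $X=\prod W_i$ and $D=\dim X$. Let $\lambda_1,\dots,\lambda_s\ge1$ be \emph{scales} with each $\lambda_{i+1}/\lambda_i$ negligible. For $x\in X$ write $\bar x=(x_i/\sqrt{\lambda_i})_i\in\cH^s$. A \emph{wall} is a set $\bigcup\mathrm{pr}_i^{-1}(Z_i)$, where $Z_i\subsetneq W_i$ is closed of moderate degree.

\begin{propo}\label{ineq}
Let $\psi,\chi\in\End(A^s)_\R$ have norm at most $1$, and assume $1\preceq(\psi^*L)^D\cdot X$. Let $b$ be moderate and $\theta\ge0$. Suppose that the set
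\[
S=\{x\in X(\Qb):\ |\bar x|\le b,\ |\psi\bar x|+|\chi\bar x|\le\theta\}
\]
lies in no wall. Then there is a moderate $c$ such that, for each $\eta>0$ with $1/\eta$ moderate, the inequality
\[
|\chi\bar x|\le c\,(|\psi\bar x|+\theta)+\eta\,(|\bar x|+1)
\]
holds outside some wall.
\end{propo}

\begin{proof}
\emph{Step 1: normalisation.} Composing $\psi$ and $\chi$ with a diagonal matrix with entries in $[\frac12,1]$, we may assume that the $\lambda_i$ are powers of $4$. Let $\Delta=\mathrm{diag}(\sqrt{\lambda_1/\lambda_i})$. For a large moderate $q$, choose endomorphisms $\psi',\chi'$ within $O(1)$ of $q\psi,q\chi$. Put
\[
\Phi=(\psi'\Delta,\mathrm{id}),\qquad\Psi=\chi'\Delta,\qquad N=\Phi^*L,\qquad N'=\Psi^*L.
\]
Pull-back by $\Delta$ multiplies all intersection numbers on $X$ by $\prod(\lambda_1/\lambda_i)^{w_i}$. As Hermitian forms, $N\ge\Delta^*\psi'^*L$ and $N,N'\ll q^2\Delta^*L$. Hence there is a moderate integer $u$, independent of $q$, with
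\begin{equation}\label{vol}
(uN+N')^D\cdot X\le\tfrac32\,(uN)^D\cdot X.
\end{equation}

Each component $\Theta:A^s\to A$ of $\Phi$ or $\Psi$ consists of repeated duplications followed by $O(\log q)$ additions and fixed endomorphisms. Near $0$ it is therefore given by forms of degree and height at most $q^{O(1)}\lambda_1/\lambda_s$. Replace $W_i,x,\lambda_i$ by $[m]W_i,mx,m^2\lambda_i$, for a moderate power $m$ of $2$. This changes neither $\bar x$ nor \eqref{vol}, and it makes the last bound at most $\lambda_1$.

\emph{Step 2: Taylor coefficients.} Apply Lemma \ref{ess} to each $W_i$, obtaining polynomials $f_j$ of height $\preceq\lambda_i$. Discard the wall on which $X_0$ or some $\partial f_j/\partial X_j$ vanishes in one of the factors. At a remaining point $x$, the increments $z_i$ of $X_1/X_0,\dots,X_{w_i}/X_0$ are local parameters on $W_i$. Write $x(z)$ for the resulting formal point.

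Centre $f_j$ at $x_i$ and scale it so that its derivative in the last variable is $1$. Let $F_v$ be the largest absolute value of its coefficients at the place $v$, multiplied by a suitable constant if $v\mid\infty$. For $\rho\le F_v^{-1}$, Hensel's lemma or Rouch\'e's theorem shows that the implicit function is analytic and bounded by $\rho$ on $|z_i|_v<\rho/F_v$.

An addition law now gives projective coordinates $e_i(z_i)$ for $x_i(z_i)-x_i$, with $e_i(0)$ a fixed representative of the origin. By the preceding estimate there are radii $\rho_{i,v}\le1$ such that
\[
\sum_v\log\rho_{i,v}^{-1}\le c_1\lambda_i(1+|\bar x|^2),
\]
and such that on $|z_i|_v<\rho_{i,v}$ the norm of $e_i$ is at most that of $e_i(0)$, or twice that if $v\mid\infty$. Here $c_1$ is moderate and independent of $x$, and the places carry their usual weights.

Write $\Theta x(z)=\Theta x+\Theta(x(z)-x)$ and use one more addition law. We get coordinates for $\Theta x(z)$ whose logarithmic sup norms on these polydiscs add up to $O(|\Theta x|^2+\lambda_1)$.

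Let $k$ be a large integer, not required to be moderate. Put $d_i=k\lambda_1/\lambda_i$ and give $z^a$ the weight $\sum|a_i|/d_i$. Take $\sigma=1/(2+c_1)$. Consider the linear form that sends a form $P$ of degree $uk$ to a given coefficient of $P(\Phi x(z))$ of weight at most $\sigma$. By Cauchy's inequality its height is
\begin{equation}\label{jet}
\ll uk\lambda_1\bigl(q^2|\psi\bar x|^2+|\bar x|^2+1\bigr).
\end{equation}
If $P(\Phi)$ is multiplied by monomials of degree $k$ in the coordinates of $\Psi$, the same bound holds with $|\psi\bar x|^2+|\chi\bar x|^2$ in place of $|\psi\bar x|^2$.

\emph{Step 3: zero estimate.} Let $G$ be a section of $ukN+kN'$ or of $ukN$ on $A^s$ that is non-zero on $X$. We claim that the points where $G$ has no term of weight less than $\sigma$ lie in a wall, of degree bounded independently of $G$ and $k$.

Multiply $G$ by a section, non-zero on $X$, of a complementary base point free bundle. We obtain a form of multidegree $(c_2d_i)_i$ with $c_2$ moderate. Its norm to $\prod\PP^{w_i}$ is non-zero, has multidegree $(c_3d_i)_i$ with $c_3$ moderate, and is locally divisible by $G$ on $X$. Lemma \ref{fal}, applied with $\sigma/c_3$, proves the claim.

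\emph{Step 4: the auxiliary identity.} Let $\xi,\xi'$ be two projective coordinates of $\Psi$ that are non-zero on $X$. Since $\Phi$ is an embedding, for large $k$ some monomials of degree $uk$ form a basis of $H^0(X,ukN)$. Let $M$ be their number. We look for $P,Q$ in their span with
\begin{equation}\label{aux}
\xi'^kP(\Phi)=\xi^kQ(\Phi)\quad\text{on }X.
\end{equation}
By \eqref{vol}, for large $k$ the solutions form a space of dimension at least $M/4$. By Step 3, this space is defined by the vanishing of the coefficients of weight less than $\sigma$ at the points of $S$ that were not discarded. Siegel's lemma gives a non-zero solution of height $\ll uk\lambda_1(q^2\theta^2+b^2+1)$. Both $P$ and $Q$ are non-zero on $X$.

Outside a wall, $Q(\Phi x(z))$ has a term of weight less than $\sigma$. Take one of least weight. If $\xi'(x)\ne0$, then \eqref{aux} shows that $(\xi/\xi')(x)^k$ is the ratio of the corresponding coefficients of $P$ and $Q$. Apply \eqref{jet}, divide by $k\lambda_1$ and sum over the pairs $\xi,\xi'$. Outside a wall we obtain
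\[
q^2|\chi\bar x|^2\ll u\bigl(q^2|\psi\bar x|^2+q^2\theta^2+|\bar x|^2+b^2+1\bigr).
\]
A sufficiently large moderate $q$ gives the result.
\end{proof}

Now let $\Sigma$ be thick in $W$, and let $W_i=\pi_i(W)$ for moderate endomorphisms $\pi_i$. Put $\iota=(\pi_i/\sqrt{\lambda_i})_i$.

\begin{D}
For a tame $K\subseteq\Lie A^s$, the set $\Sigma$ is \emph{$K$-flat for $\iota$} if $\iota(x-x')$ is moderate and $\psi_K\iota(x-x')$ is negligible for all $x,x'\in\Sigma$. When $s=1$ and $\iota=\lambda^{-1/2}$ we say \emph{$K$-flat at scale $\lambda$}.
\end{D}

\begin{lem}\label{flat}
The following hold after passing to a thick subset of $\Sigma$.
\begin{enumerate}[(i)]
\item Let $x_0\in A(\Qb)$ satisfy $\mu(W_i-\pi_ix_0)\preceq\lambda_i$ for all $i$. If a limit of the spaces $\iota\Lie(B_x+B_{x_0})$ meets $T_X$ trivially, then $\iota(x-x_0)$ is moderate.
\item If $\iota(x-x_0)$ is moderate and $K$ is a limit of the spaces $\iota\Lie B_x$, then $\Sigma$ is $K$-flat for $\iota$.
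\item Suppose that $\Sigma$ is $K$-flat for $\iota$, and that each $\pi_i\Sigma$ is $K_i$-flat at scale $\lambda_i$, with $K_i\cap T_{W_i}=0$. Then $\pi_i\Sigma$ is $K^{(i)}$-flat at scale $\lambda_i$, where $K^{(i)}$ is the intersection of $K$ with the $i$-th factor of $\Lie A^s$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $K$ be the limit. Apply Proposition \ref{ineq} to $\prod(W_i-\pi_ix_0)$, with $\psi=\psi_K$, $\chi=1$, $\eta=\frac12$ and $\theta=2b$. The set $S$ is Zariski dense for a suitable moderate $b$. It remains to note that $|\psi_K\iota(x-x_0)|$ is a negligible multiple of $|\iota(x-x_0)|$.

(ii) The space $\Gamma=\End(A)_\R\,x_0\subset\cH$ has bounded dimension, and the orthogonal projection onto it commutes with $\End(A)_\R$. Write $x-x_0=\gamma(x)+x^\perp$ accordingly. Both $\iota\gamma(x)$ and $\iota x^\perp$ are moderate. The projector of $B_x$ fixes $x^\perp$, so $\psi_K\iota x^\perp$ is negligible. Apply Lemma \ref{box} to $\iota\gamma(x)$.

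(iii) Translate so that $0\in\Sigma$. Proposition \ref{ineq} applies with $\psi=\bigoplus\psi_{K_i}$, $\chi=\psi_K$ and negligible $\theta$. Remove from $\Sigma$ the points that map into the wall. If $x,x'$ remain, then the point with $i$-th coordinate $\pi_ix'$ and other coordinates $\pi_jx$ is also outside the wall, and $\psi$ is negligible on its normalisation. Compare it with $(\pi_jx)_j$. For any fixed $k$, a suitable $\eta$ gives
\[
\bigl|\psi_K\bigl(0,\dots,\pi_i(x-x')/\sqrt{\lambda_i},\dots,0\bigr)\bigr|\le t^{-k}\quad\text{for all }i.
\]
For each $\nu$, take the largest $k\le\nu$ for which this holds on a subset $\Sigma'$ with $T(\Sigma')\ge T(\Sigma)/2$. The left side is then negligible on a thick set. Finally, the restriction of $\psi_K$ to the $i$-th factor has kernel $K^{(i)}$, and its non-zero singular values lie in a tame field.
\end{proof}

\section{A Bogomolov type bound modulo a subspace}\label{bog}

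\begin{propo}\label{gap}
Let $\Sigma$ be thick in $W$ and $K$-flat at scale $\lambda\ge1$. Suppose that $\lambda\preceq1+\mu(W-x)$ for all $x\in\Sigma$. Then $H(W,K)\ne0$.
\end{propo}

Assume that $H(W,K)=0$. Lemma \ref{ax}, applied to $K^+$, gives $K^+\cap T_W=0$. Since $K\subseteq K^+\subseteq K+T_W$, it follows that
\begin{equation}\label{nd}
K\cap T_W=0,\qquad K^+=K.
\end{equation}
Put $\psi=\psi_K$ and $w=\dim W$, and translate so that $0\in\Sigma$. Then $|x|^2\le b\lambda$ on $\Sigma$ for a moderate $b\ge1$, and $|\psi x|^2/\lambda$ is negligible there.

For $q\ge1$, round $q\psi+C$ to an endomorphism $\Phi_q$, where $C$ is a large fixed constant. This is an isogeny, and
\begin{equation}\label{phi}
q|\psi\xi|+|\xi|\ll|\Phi_q\xi|\ll q|\psi\xi|+|\xi|
\end{equation}
on $\Lie A$ and on $\cH$. For moderate $q$ we thus have $|\Phi_qx|^2\ll b\lambda$ on $\Sigma$.

\subsection{The case of moderate $\lambda$}
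Apply Lemma \ref{ess} to $\Phi_q(W)$. For each moderate $q$ we obtain a dense set of points of $W$ with
\begin{equation}\label{small}
q^2|\psi x|^2+|x|^2\ll b\lambda+\log(2q\deg W).
\end{equation}
Let $X=W^{w+1}$ and $D=\dim X$. Put $\psi_1=\psi^{\oplus(w+1)}$. Let $\psi_2$ be $\psi_1$ followed by subtraction of the mean of the components. By \eqref{nd}, the spaces $\psi(T_xW)$ at $w+1$ general points have zero intersection. So both $\psi_j$ are injective on $T_X$, and $M_j=\psi_j^*L$ satisfies $1\preceq M_j^D\cdot X$.

At a complex embedding of a field of definition, let $\mu_j$ be the probability measure on $X(\C)$ proportional to the $D$-th power of the invariant form of $M_j$. Then $\mu_1$ is a power of a measure $\mu_0$ on $W(\C)$.

The set where $\psi$ has a singular value less than $\alpha$ on $T_xW$ has $\mu_0$-measure at most $\alpha^2\deg W/((\psi^*L)^w\cdot W)$. Choose $\alpha$, with $1/\alpha$ moderate, so that this is at most $\frac12$. Cover the remaining part of the Grassmannian by $\rho^{-O(1)}$ balls of radius $\rho$, much smaller than $\alpha$. One ball has measure at least $\rho^{O(1)}$. Let $0\le f_0\le1$ be smooth, equal to $1$ on that ball and supported in the doubled ball, with $C^2$-norm $O(\rho^{-2})$. Put $f=\prod_if_0(T_{x_i}W)$.

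On the support of $f$, there is a tangent vector to $X$ whose components all lie within $O(\rho)$ of one unit vector. So the ratio of the top forms of $M_2$ and $M_1$ is $O(\rho^2/\alpha^2)$ there. For suitable $\rho$ with $1/\rho$ moderate, this gives
\[
\int f\,d\mu_1-\int f\,d\mu_2\ge\frac12\int f\,d\mu_1\ge\gamma,
\]
with $1/\gamma$ moderate and independent of the embedding. We make this choice at every embedding, compatibly with complex conjugation, and average over the embeddings.

Pass to the normalised graph of the Gauss map of $X$. Let $\bar G$ be the pull-back of the product of the Pl\"ucker bundles, with Fubini--Study metrics. For a moderate integer $c$, both $c\bar G$ and $c\bar G+\bar{\mathcal O}(f)$ are nef. By Lemma \ref{ess}, the Gauss map is given by forms of moderate degree and height. So the sum of these two bundles and of the canonically metrised $\bar L$ has moderate degree and moderate essential minimum. By Zhang's inequality, all mixed arithmetic intersection numbers of the three bundles and the $\bar M_j$ are moderate.

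Take a generic sequence $(x_k)$ in $X$ whose coordinates satisfy \eqref{small}. Apply \eqref{yuan} to $\bar M_j+\tau\bar{\mathcal O}(f)$, written as a difference using the two nef bundles above. Real coefficients are allowed by continuity, as $|x_k|$ is bounded. Since $\bar M_j^{D+1}\ge0$, for $|\tau|\le1$ we get
\[
\liminf_k\bigl(|\psi_jx_k|^2+\tau f(x_k)\bigr)\ge\tau\int f\,d\mu_j-c'\tau^2.
\]
Here $f(x_k)$ is the average over the Galois orbit, and $c'\ge1$ is moderate and independent of $q$. Add the inequalities for $(j,\tau)=(1,\gamma/4c')$ and $(2,-\gamma/4c')$. Then
\[
\gamma^2/c'\ll q^{-2}\bigl(b\lambda+\log(2q\deg W)\bigr),
\]
which fails for large moderate $q$.

\subsection{The case where $\lambda$ is not moderate}
We shall find local equations for $W$ of height much smaller than $\lambda$, and then recover $W$ from a jet. Let $m$ be a moderate integer, to be chosen last, and let $Y$ be a component of $[m]^{-1}W$.

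\emph{Step 1: $\psi$ has rank greater than $w$ on $T_Z$ for every irreducible $Z\supsetneq Y$.} An invariant holomorphic form that vanishes on $Z$ vanishes on $Y$, as one sees on a resolution of $Z$. So the rank of any linear map on $T_Y$ is at most its rank on $T_Z$. Suppose that $\psi$ has rank $w$ on $T_Z$. Lemma \ref{ax} gives $H\ne0$ with $\Lie H\subseteq K+T_Z$. For $\xi\in\Lie H\setminus K$, the projection modulo $K+\C\xi$ has rank less than $w$ on $T_Z$, hence on $T_Y$. Thus $\Lie H\subseteq K^+$, a contradiction.

\emph{Step 2: equations for $Y$.} Let $\mathrm{Bs}(N)$ be the common zero set of the sections of $N$ that vanish on $Y$. We claim that $Y$ is a component of $\mathrm{Bs}(c\Phi_q^*L)$, for some moderate $q$ and some even $c$ with $4\le c\ll1$.

Let $N_0=c_0\Phi_{q_0}^*L$ be of this kind, and suppose that the largest components of $\mathrm{Bs}(N_0)$ containing $Y$ have dimension $p>w$. By \eqref{phi}, there is an even $c\ll c_0$ such that, for all $q\ge q_0$, the bundle $N=c\Phi_q^*L$ exceeds $N_0$ by twice an ample bundle. Then
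\[
\mathrm{Bs}((n+1)N)\subseteq\mathrm{Bs}(N)\subseteq\mathrm{Bs}(N_0).
\]
Suppose that one of these components $Z$ lies in $\mathrm{Bs}((n+1)N)$. Then $Z$ and $Y$ impose the same conditions on $(n+1)N$. Lemma \ref{interp} and \eqref{hilb} give
\[
q^{2w+2}\,(\psi^*L)^{w+1}\cdot L^{p-w-1}\cdot Z\ll N^p\cdot Z\ll N^w\cdot Y\ll q^{2w}\deg Y.
\]
The intersection number on the left is positive by Step 1. Its inverse is moderate, because $\deg Z$ is moderate and $K$ is tame. A large moderate $q$ therefore excludes every such $Z$ and lowers $p$. At most $n$ repetitions prove the claim.

Choose $\hat\Phi$ with $\Phi_q\hat\Phi=[k]$ and $k$ moderate. Put $\vartheta=m\hat\Phi$ and $d=ck^2$, and let $\tilde Y$ be a component of $\hat\Phi^{-1}(Y)$. Then $\tilde Y\subset\PP^l$ is a component of the zero set of forms of degree $d$. The set $\tilde\Sigma=\tilde Y\cap\vartheta^{-1}(\Sigma)$ is thick in $\tilde Y$. Its points satisfy $d|y|^2=c|\Phi_q\vartheta y|^2/m^2\ll b\lambda/m^2$.

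Call a height \emph{small} if it is at most $c_1\lambda/m^2+c_2$, where $c_1,c_2$ are moderate and $c_1$ does not depend on $m$. Thus $d\,h(y)$ is small on $\tilde\Sigma$.

\emph{Step 3: small equations with bounded multiplicity.} Put $e_0=2(l+1)^{l+1}$. Let $\mathfrak a$ be the $(e_0+1)$-th power of the ideal sheaf generated by the forms of degree $d$ vanishing on $\tilde Y$. Put $d_1=(e_0+1)d$ and $d_2=(l+1)d_1$. By \eqref{hilb}, the number $M$ of conditions that $\tilde Y$ imposes on forms of degree $d_2$ is at most $\frac12e_0d_1^w\deg\tilde Y$.

These conditions are given by evaluation at points of $\tilde\Sigma$. By Siegel's lemma, the forms of degree $d_2$ vanishing on $\tilde Y$ have a basis in which all but at most $M$ elements have small height. Let $\mathfrak j$ be the ideal sheaf generated by the small ones. Then $\mathfrak j+\mathfrak a$ imposes at most $2M$ conditions. By Lemma \ref{interp}, its colength along $\tilde Y$ is at most $e_0$. In the local ring $(\mathcal O_{\PP^l,\tilde Y},\mathfrak m)$ we get $\mathfrak m^{e_0}\subseteq\mathfrak j+\mathfrak m^{e_0+1}$, so $\mathfrak m^{e_0}\subseteq\mathfrak j$ by Nakayama's lemma.

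Take $l-w$ general linear combinations of the generators of $\mathfrak j$. Their colength along $\tilde Y$ is the Samuel multiplicity of $\mathfrak j$, which is at most $e:=e_0^l$. The other components of their zero set have moderate total degree. Choose $y\in\tilde\Sigma$ outside these components, such that $x=\vartheta y$ is smooth on $W$. A complete intersection has no embedded components, so at $y$ we have
\begin{equation}\label{loc}
\mathcal I_{\tilde Y}^{\,e}\subseteq\mathfrak j\subseteq\mathcal I_{\tilde Y}.
\end{equation}

\emph{Step 4: recovering $W$.} Let $(R,\mathfrak n)$ be the ring of formal power series on $\Lie A$ over $\Qb$. Since $\vartheta$ is \'etale, the map $z\mapsto y+\exp((d\vartheta)^{-1}z)$ pulls the ideal of $\tilde Y$ back to the ideal of $W-x$ at $0$, in exponential coordinates. Let $\hat{\mathfrak j}\subseteq R$ be the pull-back of $\mathfrak j$.

Put $J=e(\deg W)^2+1$, which does not depend on $m$. An addition law shows that the generators of $\hat{\mathfrak j}$, truncated modulo $\mathfrak n^J$, have small height. Indeed their own heights and $d_2h(y)$ are small, and the remaining contributions are moderate. Consider the space of forms $G$ of degree $e\deg W$ with
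\[
G(\exp z)\in\hat{\mathfrak j}+\mathfrak n^J.
\]
It is given by linear algebra in moderate dimension independent of $m$, with data of small height. So it has a basis of small height.

Each such $G$ vanishes on $W-x$ to order at least $J$ at $0$, hence identically by B\'ezout's theorem. By \eqref{loc}, the space contains the $e$-th power of every form of degree $\deg W$ vanishing on $W-x$. So its zero set is $W-x$, and \eqref{bez} gives
\[
\min_{x\in\Sigma}\mu(W-x)\le c_1\lambda/m^2+c_2,
\]
with $c_1$ independent of $m$. Since $\lambda$ is not moderate, a large moderate $m$ contradicts the hypothesis $\lambda\preceq1+\mu(W-x)$. This proves Proposition \ref{gap}.\qed

\section{Torsion anomalous points}\label{pts}

Suppose that the set $\Sigma$ of Proposition \ref{points} is thick. We replace it freely by thick subsets.

\begin{proof}[{\bf Proof of Proposition \ref{points} for $r\le1$}]
A translate of an abelian subvariety through a point of $\Sigma$ has relative codimension at most $r$. So none of positive dimension lies in $W$. In particular $W$ has finite stabiliser, and every line meets $T_W$ trivially. By Theorem \ref{ml}, $\Sigma$ cannot lie in a group of bounded rank. This settles $r=0$.

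Let $r=1$, so that each $B_x$ is an elliptic curve. Let the line $K$ be a limit of the $\Lie B_x$, and put $H=H(W,K)$.

\emph{Case 1: $H=0$.} Choose $x_0\in\Sigma$ minimising $\lambda=1+\mu(W-x_0)$. Let $K'\supseteq K$ be a limit of the $\Lie(B_x+B_{x_0})$. By Lemma \ref{hull}, taking the two limits together does not change $H$. If $K'\cap T_W\ne0$, then $K'+T_W=K+T_W$, and Lemma \ref{ax} contradicts $H=0$. Hence Lemma \ref{flat}(i),(ii) make $\Sigma$ $K$-flat at scale $\lambda$. This contradicts Proposition \ref{gap}.

\emph{Case 2: $H\ne0$.} Then $\Lie H+T_W=K+T_W$. Let $\pi_2$ be a moderate endomorphism whose kernel has identity component $H$. Put $\pi_1=1$ and $W_i=\pi_i(W)$. By the maximality of $H$, the stabiliser of $W_2$ is finite. As $\pi_2K\subseteq T_{W_2}$, it follows that $\pi_2K=0$.

Suppose that $W_2$ is a point $p$. Then $W$ has codimension one in a translate of $H$. Since $\delta(W)\ge2$, the point $p$ is not torsion. So $\pi_2$ has finite kernel on each $B_x$, and $\Sigma$ lies in the division group of $\End(A)p$. We have excluded this, so $\dim W_2>0$.

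We may assume that
\[
1+\mu(W_i)\preceq|\pi_ix|^2\preceq1+\mu(W_i)\qquad(i=1,2,\ x\in\Sigma).
\]
The upper bound is Lemma \ref{flat}(i) with one factor and $x_0=0$. If the lower bound failed on a thick subset, the image of that subset would be $0$-flat at scale $1+\mu(W_i)$, and Proposition \ref{gap} would give $W_i$ an infinite stabiliser.

By Lemma \ref{box}, we may now assume that $|\pi_2x|/|x|$ equals a constant $\tau>0$ up to a negligible relative error. This ratio is also the norm of $\pi_2$ on $\Lie B_x$, so $\tau$ is negligible. Choose $x_0\in\Sigma$ minimising
\[
\lambda_1=\bigl(1+\mu(W_1-x_0)\bigr)+\tau^{-2}\bigl(1+\mu(W_2-\pi_2x_0)\bigr),
\]
and put $\lambda_2=\tau^2\lambda_1$. With $\iota=(\pi_i/\sqrt{\lambda_i})_i$, take limits $\tilde K\subseteq\tilde K'$ of $\iota\Lie B_x$ and $\iota\Lie(B_x+B_{x_0})$. By the choice of $\tau$, the line $\tilde K$ is spanned by a vector $z=(z_1,z_2)$ with both entries non-zero.

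We claim that $\tilde K'$ meets $T_{W_1}\times T_{W_2}$ trivially. Otherwise $\tilde K'$ has a basis $z,z'$, and for general $(y_1,y_2)$ there is a scalar $a$ with $z'+az\in T_{y_1}W_1\times T_{y_2}W_2$. Since $z_i\notin T_{W_i}$, this scalar is determined by $y_1$ alone and also by $y_2$ alone. So it is constant. Both stabilisers are finite, hence $z'+az=0$, which is absurd.

By Lemma \ref{flat}(i),(ii), $\Sigma$ is $\tilde K$-flat for $\iota$. Part (iii), with $K_i=\C z_i$, shows that $\pi_i\Sigma$ is $0$-flat at scale $\lambda_i$ for both $i$. By the choice of $x_0$, one of the two inequalities $\lambda_i\le2(1+\mu(W_i-\pi_ix))$ holds on a thick subset. Proposition \ref{gap} then gives that $W_i$ an infinite stabiliser, a contradiction.
\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{points} for $r\ge2$}]
We first show that
\begin{equation}\label{star}
U\cap T_W=0\quad\text{for every complex subspace $U$ with }\dim U\le3r.
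\end{equation}
Otherwise Lemma \ref{ax} gives $H$ such that the fibres of $W\to A/H$ have positive dimension, and codimension at most $3r-1$ in translates of $H$. A component $F$ of the fibre through a point of $\Sigma$ then has $\delta(F)\le4r-1$, against the hypothesis.

For $i=1,\dots,r+1$ we construct moderate endomorphisms $\pi_i$, scales $\lambda_i$ and non-zero tame subspaces $K_i$, with $W_i=\pi_i(W)$, such that:
\begin{enumerate}[(a)]
\item $\dim\ker\pi_i\le\sum_{j<i}\dim K_j$;
\item $\pi_i\Sigma$ is $K_i$-flat at scale $\lambda_i$, and no thick subset of $\Sigma$ has this property for a subspace of smaller dimension;
\item $\lambda_i/\lambda_{i-1}$ is negligible if $i>1$;
\item $\sum_{j\le i}\dim K_j\le r$.
\end{enumerate}
For $i=r+1$, property (d) is absurd.

Put $\pi_1=1$. For $i>1$, Lemma \ref{hull} gives a moderate $\varpi$ whose kernel has identity component $H(W_{i-1},K_{i-1})$. Put $\pi_i=\varpi\pi_{i-1}$. The previous stage shows that $K_{i-1}^+=K_{i-1}$, so (a) holds and $\dim\ker\pi_i\le r$. By \eqref{star}, $\dim W_i=\dim W$, and every subspace of dimension at most $2r$ meets $T_{W_i}$ trivially. In particular $K^+=K$ on $W_i$ whenever $\dim K\le r$.

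Choose $x_0\in\Sigma$ minimising $\lambda_i=1+\mu(W_i-\pi_ix_0)$. Lemma \ref{flat}(i),(ii), with one factor, make $\pi_i\Sigma$ flat at scale $\lambda_i$ for a subspace of dimension at most $r$. Shrink $\Sigma$ and choose $K_i$ of least dimension, so that (b) holds. Proposition \ref{gap} gives $K_i\ne0$.

For $i>1$, the set $\pi_i\Sigma$ is also $\varpi K_{i-1}$-flat at scale $\lambda_{i-1}$. By the choice of $\varpi$, we have $H(W_i,\varpi K_{i-1})=0$. Proposition \ref{gap} therefore excludes $\lambda_{i-1}\preceq\lambda_i$, which proves (c).

Finally put $\iota=(\pi_j/\sqrt{\lambda_j})_{j\le i}$. By (b) and Lemma \ref{flat}(ii), $\Sigma$ is $K$-flat for $\iota$, with $\dim K\le r$. By Lemma \ref{flat}(iii) and the minimality in (b), $\dim K^{(j)}\ge\dim K_j$ for every $j\le i$. The spaces $K^{(j)}$ are independent subspaces of $K$, and (d) follows.
\end{proof}

\end{document}
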